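\documentclass{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\supp}{\operatorname{supp}}

\title[Nearly optimal embeddings of Alexandrov spaces]{Bi-Lipschitz embeddings of Alexandrov spaces with nearly optimal distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete $n$-dimensional Alexandrov space of nonnegative curvature embeds into a Euclidean space $\R^{N(n)}$ with distortion $O(\sqrt{n\log n})$. Flat tori show that the exponent $1/2$ is optimal. If the curvature is at least $-1$, then sets of diameter $D$ embed with distortion $O((1+D)\sqrt{n\log n})$, and the linear dependence on $D$ is optimal. In particular, the distortion of flat and elliptic orbifolds grows polynomially in the dimension, as Eriksson-Bique suspected. The proof uses Gibbs measures and a gradient flow to add a new scale to a given Lipschitz map, at almost no cost in the Lipschitz constant.
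\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

By John's theorem \cite{John}, an $n$-dimensional normed space is Euclidean up to a factor $\sqrt n$. We prove an analogous statement for spaces with a lower curvature bound.

\begin{definition}
A map $f\colon X\to Y$ of metric spaces has \emph{distortion} at most $L$ if there is a $t>0$ such that
\[
t\,d(x,y)\le d(f(x),f(y))\le Lt\,d(x,y)\qquad\text{for all }x,y\in X.
\]
\end{definition}

Eriksson-Bique \cite{EB} proved that bounded subsets of manifolds and orbifolds with $|K|\le1$ embed into Euclidean space, with distortion and target dimension controlled by their dimension and diameter. He conjectured that a lower curvature bound is enough, and Zolotov \cite{Zol} proved this. These theorems leave open how large the distortion really is. For flat and elliptic orbifolds the bound in \cite{EB} is $e^{Cn^4\log n}$, and the last of the open problems there suggests that the truth is polynomial in $n$. We determine the exponent of growth, for all Alexandrov spaces at once.

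Throughout the paper $n\geq 2$, and $C$ denotes absolute constants. Alexandrov spaces are complete, and may have boundary.

\begin{theorem}\label{thm:main}
Every $n$-dimensional Alexandrov space with curvature $\ge0$ embeds into $\R^{N(n)}$ with distortion at most $C\sqrt{n\log n}$.
\end{theorem}

\begin{theorem}\label{thm:local}
Every subset of diameter at most $D$ in an $n$-dimensional Alexandrov space with curvature $\ge-1$ embeds into $\R^{N(n,D)}$ with distortion at most $C(1+D)\sqrt{n\log n}$.
\end{theorem}

Nothing is assumed about volume or injectivity radius, and the space in Theorem \ref{thm:main} need not be compact.

\medskip\noindent\textbf{Remark on sharpness.} Khot and Naor \cite{KN} found flat $n$-tori on which every map to Hilbert space has distortion $\Omega(\sqrt n)$. So both theorems are optimal in $n$ up to the factor $\sqrt{\log n}$. The dependence on $D$ is optimal already for $n=2$. To see this, glue copies of one hyperbolic pair of pants according to a cubic expander on $v$ vertices. The surface has diameter $O(\log v)$ and contains a uniformly bi-Lipschitz copy of the vertex set. Hence it requires distortion $\Omega(\log v)$ by \cite{LLR}.

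\medskip
Theorem \ref{thm:main} contains the answer to the question in \cite{EB}.

\begin{corollary}\label{cor:orb}
Every connected complete flat or elliptic $n$-orbifold embeds into $\R^{N(n)}$ with distortion at most $C\sqrt{n\log n}$. So does every quotient of $\R^n$ by a closed group of isometries.
\end{corollary}

Nash's theorem preserves the lengths of curves, but gives no control on chords. The two kinds of control can be combined.

\begin{corollary}\label{cor:nash}
Every closed connected Riemannian $n$-manifold with nonnegative sectional curvature has a smooth isometric embedding into $\R^{N(n)}$ with distortion at most $C\sqrt{n\log n}$.
\end{corollary}

\subsection{Outline of method}

It is not hard to separate the pairs of points at one given distance. The difficulty is to treat infinitely many scales with a bounded Lipschitz constant, and the usual gluing arguments lose a factor at every step. Our main tool is a step that loses almost nothing.

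\begin{theorem}\label{thm:refine}
Let $X$ be an $n$-dimensional Alexandrov space with curvature $\ge-1$, let $F\colon X\to H$ be a $1$-Lipschitz map to a separable Hilbert space, and let $0<\rho\le1/2$. Then there are a separable Hilbert space $\widehat H\supset H$ and a $(1+\rho)$-Lipschitz map $\widehat F\colon X\to\widehat H$ such that $|\widehat F-F|\le4\rho$ everywhere, and
\[
|\widehat F(x)-\widehat F(y)|\ge\frac{\rho}{2\sqrt n}\qquad\text{whenever }d(x,y)\ge40\rho.
\]
\end{theorem}

The map $F$ is arbitrary, so the theorem can be iterated. Along scales decreasing by a factor of about $\sqrt n$, later steps do not undo earlier ones, and the Lipschitz constants form a convergent product. About $\log n$ such sequences cover all scales. This is the only source of the logarithm.

To prove Theorem \ref{thm:refine} we attach to each point $x$ a probability density, which is roughly
\[
q_x(z)\propto\exp\Big(-\frac{d(x,z)^2-|F(z)-F(x)|^2}{s}\Big),\qquad s=\frac{\rho^2}{n}.
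\]
The exponent measures only the part of the distance that $F$ misses. We replace $F(x)$ by the mean of $F$ under $q_x$, and add the new coordinate $\sqrt{s\,q_x}\in L^2(X)$. Laplacian comparison shows that the new coordinate separates the pairs that $F$ did not. An entropy identity and triangle comparison bound the Lipschitz constant of the new map, up to an error given by the second derivative of a free energy $U$. The gradient flow of $U$ contracts distances by the same error, and we cancel it by averaging along the flow.

This gives embeddings into Hilbert space. To make the target finite dimensional, we use strainers to show that only boundedly many scales need their own coordinates near any point.

\subsection{Previous work}

For flat tori, Haviv and Regev \cite{HR} obtained the bound $O(n\sqrt{\log n})$, and Agarwal, Regev and Tang \cite{ART} improved it to $O(\sqrt{n\log n})$. Both papers embed into Hilbert space, and both separate scales using the structure of the lattice. Theorem \ref{thm:main} extends the second bound to all nonnegatively curved spaces, and to a target of bounded dimension. Many particular orbit spaces are treated in \cite{BDMQV}. We know of no published polynomial bound for general flat manifolds. The induction in \cite{Zol} takes exponentially many steps in $n$, and each step increases the distortion.

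Several ingredients come from earlier work. When $F=0$, our new coordinate is a version of the Gaussian embedding of \cite{HR}. The choice of the centre of $q_x$ is an entropic version of the minimax step in Kirszbraun's theorem, which Lang and Schroeder \cite{LS} extended to Alexandrov spaces. Gradient flows of semiconcave functions were developed by Perelman and Petrunin; see \cite{Pet07}. The reduction of dimension uses the colouring argument of Assouad \cite{Ass}, Whitney decompositions as in \cite{Seo,Zol}, and the angle packing idea of \cite{LOZ}. Some geometry is needed for that reduction, since the problem of Lang and Plaut \cite{LP} on doubling subsets of Hilbert space has a negative answer \cite{OAI}.

\subsection{Open problems}

We have not been able to remove the logarithm.

\begin{conjecture}
The distortion in Theorem \ref{thm:main} can be improved to $C\sqrt n$.
\end{conjecture}

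Our bound on the distortion is effective, but $N(n)$ comes in part from a compactness argument. We do not know whether it can be taken polynomial in $n$.

\subsection{Outline}

Section \ref{sec:ex} motivates the construction, and Section \ref{sec:tools} collects standard tools. The embedding into Hilbert space is built in Sections \ref{sec:one} and \ref{sec:all}. The rest of Section \ref{sec:con} reduces the dimension and proves the main theorems. The appendix contains the proofs of two lemmas on strainers.

\section{Three key examples}\label{sec:ex}

This section is informal and is not used in the proofs.

\subsection{Flat tori}
Let $X$ be a flat torus and $F=0$. Then $q_x\propto e^{-d(x,\cdot)^2/s}$ is concentrated within distance about $\sqrt{ns}$ of $x$. The map $x\mapsto\sqrt{s\,q_x}$ is $1$-Lipschitz, and it separates points at distance $C\sqrt{ns}$ by about $\sqrt s$. This accounts for the factor $\sqrt n$. However, the direct sum of these maps over $k$ small scales has Lipschitz constant about $\sqrt k$.

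\subsection{Products}
Let $X=\R^k\times Y$, where $Y$ is a small torus, and let $F$ be the projection to $\R^k$. The exponent of $q_x$ now depends only on the $Y$ coordinate. So the new coordinate is constant in the directions where $F$ has used up the Lipschitz constant. This density is not integrable. In the proof we replace $d^2$ by $2(\cosh d-1)$, which restores integrability and also handles negative curvature.

\subsection{Cones}
Let $X$ be a cone and $F=0$, and put $U(x)=-s\log\int e^{-d(x,z)^2/s}\,dz$. On a torus this function is constant. On a cone it has a peak at the tip, and our bound for the derivative of $\sqrt{s\,q_x}$ contains the large term $-U''$. The gradient flow of $U$ pushes points towards the tip, and contracts distances at the rate $-U''$.

\section{Frequently used results}\label{sec:tools}

From now on $X$ is an $n$-dimensional Alexandrov space with curvature $\ge-1$, and $m$ is its Hausdorff measure. A space with boundary embeds isometrically in its double, which has the same curvature bound \cite{Per}. So we assume that $X$ has no boundary. Geodesics are minimizing and have unit speed. Hilbert spaces are separable. We write $B(x,r)$ for open balls, and
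\[
\lip f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}.
\]
Since $X$ is geodesic, a map with $\lip f\le L$ everywhere is $L$-Lipschitz.

\subsection{Calculus on Alexandrov spaces}

General references are \cite{BGP,AKP}. The space $X$ is proper and satisfies the Bishop and Bishop--Gromov inequalities. If geodesics from $p$ to $y$ and to $z$ have lengths $a,b$ and make an angle $\theta$, then
\begin{equation}\label{eq:hinge}
\cosh d(y,z)\le\cosh a\cosh b-\sinh a\sinh b\cos\theta .
\end{equation}
Adjacent angles at an interior point of a geodesic add up to $\pi$.

Almost every point has tangent cone $\R^n$. A locally Lipschitz real function is differentiable almost everywhere, with the usual rules of calculus. For fixed $x$, almost every $z$ is joined to $x$ by a unique geodesic, whose direction at $z$ is $-\nabla d(x,\cdot)$. For these facts see \cite{OS,Ber}. Put
\[
v_x=\cosh d(x,\cdot).
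\]
By \cite{KMS,Pet11,ZZ}, $(X,d,m)$ is an $\mathrm{RCD}(-(n-1),n)$ space. We need the following two consequences, for which see \cite{AGS} and \cite{Gig}.

\begin{lemma}\label{lem:calc}
\textup{(a)} If $f$ is locally Lipschitz and $|\nabla f|\le L$ almost everywhere in an open set, then $f$ is locally $L$-Lipschitz in that set.

\textup{(b)} If $\phi\ge0$ is Lipschitz with compact support, then
\[
-\int\langle\nabla\phi,\nabla v_x\rangle\,dm\le n\int\phi\,v_x\,dm .
\]
\end{lemma}

A function $U$ is \emph{$\lambda$-concave} if $U(\gamma(t))-\lambda t^2/2$ is concave for every geodesic $\gamma$. The next lemma is contained in \cite[Sections 1.3 and 2.1]{Pet07}; its inequality is the first variation formula.

\begin{lemma}\label{lem:flow}
Let $U\colon X\to\R$ be $L$-Lipschitz and $\lambda$-concave. Every point $x$ starts a unique gradient curve $x_t$, $t\ge0$, and this curve is $L$-Lipschitz. Let $\ell(t)=d(x_t,y_t)$. For almost every $t$ with $\ell(t)>0$, and any geodesic $\gamma\colon[0,\ell]\to X$ from $x_t$ to $y_t$,
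\[
\ell'(t)\le(U\circ\gamma)'(\ell-)-(U\circ\gamma)'(0+).
\]
\end{lemma}

\subsection{Embedding lemmas}

\begin{lemma}\label{lem:part}
There is $K=K(n)$ with the following property. Let $R\colon X\to[0,1]$ be $1$-Lipschitz, let $\Omega=\{R>0\}$, and let $0<\tau\le1/100$. Then there are points $p_\alpha\in\Omega$ and functions $\psi_\alpha\colon\Omega\to[0,1]$ such that, with $t_\alpha=\tau R(p_\alpha)$:
\begin{itemize}
\item $d(p_\alpha,p_\beta)\ge\min(t_\alpha,t_\beta)$ for $\alpha\neq\beta$, and each ball $B(p_\alpha,4t_\alpha)$ meets at most $K$ of the balls $B(p_\beta,4t_\beta)$;
\item $\psi_\alpha=0$ outside $B(p_\alpha,2t_\alpha)$, and $\sum\psi_\alpha^2=1$;
\item the map $\psi=(\psi_\alpha)\colon\Omega\to\ell_2$ satisfies $\lip\psi\le K/(\tau R)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a maximal family of points with the stated separation. The balls $B(p_\alpha,t_\alpha)$ cover $\Omega$. On $B(p_\alpha,4t_\alpha)$ we have $|R-R(p_\alpha)|\le R(p_\alpha)/25$. So balls that meet have comparable radii, and Bishop--Gromov bounds their number. The vector with entries $(2-d(\cdot,p_\alpha)/t_\alpha)_+$ has norm at least $1$ on $\Omega$. Let $\psi$ be its normalization.
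\end{proof}

The Gaussian kernel is positive definite \cite{Sch}. So for each Hilbert space $H$ and each $a>0$ there is a map $W_a$ from $H$ to a Hilbert space with
\[
\langle W_a(h),W_a(h')\rangle=a^2\exp\big(-|h-h'|^2/2a^2\big).
\]
Writing $t=|h-h'|^2$, we get
\begin{equation}\label{eq:wrap}
|W_a(h)|=a,\qquad\frac{t}{1+t/2a^2}\le|W_a(h)-W_a(h')|^2\le t.
\end{equation}

\subsection{Strainers}

These are needed only from Section \ref{sec:active} on.

\begin{definition}
A \emph{$(k,\delta)$-strainer} at $p$ consists of pairs of points $(a_1,b_1),\dots,(a_k,b_k)$ whose hyperbolic comparison angles at $p$ satisfy the following. The angle between $a_i$ and $b_i$ exceeds $\pi-\delta$. The angle between any two points from different pairs exceeds $\pi/2-\delta$. The \emph{size} of the strainer is the least distance from $p$ to these points. Its \emph{strainer map} is $\varphi=(d(a_i,\cdot))_{i\le k}$. For $k=0$ the size is infinite and $\varphi=0$.
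\end{definition}

For small $\delta(n)>0$, no point has an $(n+1,\delta(n))$-strainer \cite{BGP}. We take $\delta(n)\le 1/(100n)$. The following two lemmas are proved in the appendix.

\begin{lemma}\label{lem:stable}
For $0<\delta\le\delta(n)$ there is $\sigma=\sigma(\delta)\in(0,1/100)$ such that the following holds for $1\le k\le n$ and $0<r\le1$. Suppose that $p$ has a $(k,\delta)$-strainer of size at least $r$. Then some collection of $k$ pairs is a $(k,2\delta)$-strainer of size at least $r/2$ at every point of $B(p,\sigma r)$, and its strainer map is $2$-Lipschitz on that ball.
\end{lemma}

\begin{lemma}\label{lem:dich}
For every $\delta'>0$ there is $\theta>0$ such that the following holds for every $\Lambda\ge1$ and all sufficiently small $\delta>0$, depending on $n,\delta',\Lambda$. Let $0\le k\le n$ and $0<r\le\delta$. Let $p$ have a $(k,\delta)$-strainer of size at least $r/\delta$, with strainer map $\varphi$. Suppose that $x,y\in B(p,\Lambda r)$ satisfy
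\[
d(x,y)\ge|\varphi(x)-\varphi(y)|+r/4,
\]
and that neither of them has a $(k+1,\delta')$-strainer of size at least $r/100$. Then some geodesic from $p$ of length at least $r/10$ makes an angle greater than $\theta$ with every geodesic from $p$ of length at least $3\Lambda r$.
\end{lemma}

\section{Construction of embeddings}\label{sec:con}

\subsection{Adding one scale}\label{sec:one}

Here we prove Theorem \ref{thm:refine}. Fix $F$ and $\rho$, and set
\[
s=\rho^2/n,\qquad\lambda=1+2\rho,\qquad c_x=2(v_x-1)\ge d(x,\cdot)^2.
\]
For $x\in X$ and $h\in H$ let
\[
Z(x,h)=\int_X\exp\Big(\frac{|F(z)-h|^2-c_x(z)}{s}\Big)\,dm(z).
\]
The integrand decays doubly exponentially in $d(x,z)$, while volume grows at most exponentially. This justifies all the integrations and differentiations below. As a function of $h$, $Z(x,h)$ is differentiable, strictly convex and coercive. Let $G(x)$ be its unique minimizer, and define
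\[
U(x)=-s\log Z(x,G(x)),\qquad u_x=c_x-|F-G(x)|^2,\qquad q_x=e^{(U(x)-u_x)/s}.
\]
Then $q_x\,dm$ is a probability measure, and we write $\E_x$ for its expectation. The derivative of $Z(x,\cdot)$ vanishes at $G(x)$, which means that
\begin{equation}\label{eq:mean}
G(x)=\E_xF.
\end{equation}

\begin{lemma}\label{lem:moment}
Let $e_x=\E_xv_x-1$. Then $\E_xu_x\ge|G(x)-F(x)|^2$, and
\[
\tfrac14\E_x|\nabla u_x|^2+\E_xu_x+e_x^2\le2\rho^2 .
\]
In particular $|G-F|\le2\rho$ and $\E_xv_x\le\lambda$.
\end{lemma}

\begin{proof}
We drop the subscript $x$. By \eqref{eq:mean},
\[
\E u=\E\big[c-|F-F(x)|^2\big]+|G(x)-F(x)|^2.
\]
The bracket is nonnegative because $F$ is $1$-Lipschitz. This proves the first claim.

The real function $g=|F-G(x)|$ is $1$-Lipschitz, and $u=2(v-1)-g^2$. Almost everywhere we have $\frac12\nabla u=\nabla v-g\nabla g$ and $|\nabla v|^2=v^2-1$. Therefore
\begin{align*}
\tfrac14|\nabla u|^2&\le|\nabla v|^2-2g\langle\nabla g,\nabla v\rangle+g^2\\
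&=\langle\nabla u,\nabla v\rangle-(v^2-1)+g^2
=\langle\nabla u,\nabla v\rangle-u-(v-1)^2.
\end{align*}
Apply Lemma \ref{lem:calc}(b) to $q$ times a cutoff, and let the cutoff tend to $1$. Since $\nabla q=-q\nabla u/s$, this gives $\E\langle\nabla u,\nabla v\rangle\le ns\,\E v=\rho^2(1+e)$. With Jensen's inequality we obtain
\[
\tfrac14\E|\nabla u|^2+\E u+e^2\le\rho^2(1+e).
\]
All three terms on the left are nonnegative. So $e^2\le(1+e)/4$, which forces $e\le1$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:sep}
If $d(x,y)-|G(x)-G(y)|\ge12\rho$, then $\|\sqrt{q_x}-\sqrt{q_y}\|_{L^2}\ge1$.
\end{lemma}

\begin{proof}
Let $z$ be a point at distances $a,b$ from $x,y$, and let $\theta$ be the angle at $z$ between the geodesics to them. For almost every $z$, \eqref{eq:hinge} gives
\begin{align*}
|\nabla v_x-\nabla v_y|^2&=\sinh^2a+\sinh^2b-2\sinh a\sinh b\cos\theta\\
&\ge(\cosh a-\cosh b)^2+2\cosh d(x,y)-2\ \ge\ d(x,y)^2.
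\end{align*}
Up to an additive constant,
\[
u_x-u_y=2(v_x-v_y)+2\langle F,G(x)-G(y)\rangle.
\]
The last term is $2|G(x)-G(y)|$-Lipschitz. Hence $|\nabla u_x|+|\nabla u_y|\ge24\rho$ almost everywhere.

Let $A=\{|\nabla u_x|\le12\rho\}$, so that $|\nabla u_y|\ge12\rho$ almost everywhere on $A$. By Lemma \ref{lem:moment} and Chebyshev's inequality, both $\int_{X\setminus A}q_x$ and $\int_Aq_y$ are at most $8/144=1/18$. Cauchy--Schwarz on $A$ and on its complement gives $\int\sqrt{q_xq_y}\le2/\sqrt{18}<1/2$. This proves the claim.
\end{proof}

Define
\[
T\colon X\to H\oplus L^2(X),\qquad T(x)=\big(G(x),\sqrt{s\,q_x}\big).
\]

\begin{lemma}\label{lem:U}
The map $T$ is continuous. The function $U$ is $4\rho$-Lipschitz and $2\lambda$-concave. For every geodesic $\gamma\colon[0,\ell]\to X$ from $x$ to $y$,
\begin{equation}\label{eq:key}
(U\circ\gamma)'(\ell-)-(U\circ\gamma)'(0+)\le2\lambda\ell-\frac{2|T(x)-T(y)|^2}{\sinh\ell}.
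\end{equation}
\end{lemma}

\begin{proof}
Let $p,x\in X$. By \eqref{eq:mean}, $\E_p|F-G(x)|^2=\E_p|F-G(p)|^2+|G(x)-G(p)|^2$. Substituting the definition of the densities, we get the identity
\[
s\,\E_p\log\frac{q_p}{q_x}=U(p)-U(x)+\E_p[c_x-c_p]-|G(x)-G(p)|^2.
\]
The inequality $\log w\le2(\sqrt w-1)$, applied to $w=q_x/q_p$, shows that the left side is at least $s\|\sqrt{q_x}-\sqrt{q_p}\|^2$. Thus
\begin{equation}\label{eq:star}
U(x)+|T(x)-T(p)|^2\le U(p)+\E_p[c_x-c_p].
\end{equation}
Since $v_x\le e^{d(x,p)}v_p$, the last term is at most $2\lambda(e^{d(x,p)}-1)$. Using this also with $x$ and $p$ exchanged, we see that $U$ is locally Lipschitz and $T$ is continuous.

Now let $\gamma$ be a geodesic and $p=\gamma(t)$. Let $\theta(z)$ be the angle at $p$ between the forward direction of $\gamma$ and the geodesic to $z$, and put
\[
a(t)=-2\,\E_p\big[\sinh d(p,\cdot)\cos\theta\big].
\]
From \eqref{eq:hinge}, \eqref{eq:star} and $\E_pv_p\le\lambda$ we get, for $\tau$ of either sign,
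\begin{equation}\label{eq:support}
U(\gamma(t+\tau))+|T(\gamma(t+\tau))-T(p)|^2\le U(p)+a(t)\sinh\tau+2\lambda(\cosh\tau-1).
\end{equation}
So at each interior point, $U\circ\gamma$ is touched from above by a smooth function with second derivative $2\lambda$ there. Hence $U$ is $2\lambda$-concave. Moreover $(U\circ\gamma)'(t)=a(t)$ at each interior point where the derivative exists.

Take two such points $t<t'$, and let $\tau=t'-t$. Adding \eqref{eq:support} for $(t,\tau)$ and for $(t',-\tau)$ gives
\[
\big(a(t')-a(t)\big)\sinh\tau\le4\lambda(\cosh\tau-1)-2|T(\gamma(t))-T(\gamma(t'))|^2.
\]
Divide by $\sinh\tau$ and use $(\cosh\tau-1)/\sinh\tau\le\tau/2$. Letting $t\downarrow0$ and $t'\uparrow\ell$ proves \eqref{eq:key}.

It remains to bound $\nabla U$. Let $p$ be a point with tangent cone $\R^n$ at which $U$ is differentiable. Let $\xi(z)\in\R^n$ be the direction from $p$ to $z$, multiplied by $\sinh d(p,z)$. Applying \eqref{eq:support} to geodesics starting at $p$ gives $|\nabla U(p)|\le2|\E_p\xi|$. Let $z,z'$ be independent with density $q_p$. By \eqref{eq:hinge},
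\begin{align*}
|\E_p\xi|^2=\E\langle\xi(z),\xi(z')\rangle
&\le\E\big[v_p(z)v_p(z')-\cosh d(z,z')\big]\\
&\le(1+e_p)^2-1-\tfrac12\E|F(z)-F(z')|^2\\
&=e_p^2+\E_pu_p\ \le\ 2\rho^2.
\end{align*}
In the last line we used $\E_pc_p=2e_p$, equation \eqref{eq:mean} and Lemma \ref{lem:moment}. Thus $|\nabla U|\le4\rho$ almost everywhere, and Lemma \ref{lem:calc}(a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:refine}]
Let $x_t$ be the gradient curves of $U/4$. Their speed is at most $\rho$. By Lemma \ref{lem:flow} and \eqref{eq:key}, the distance $\ell(t)=d(x_t,y_t)$ satisfies
\[
(\ell^2)'\le\lambda\ell^2-\frac{\ell}{\sinh\ell}\,|T(x_t)-T(y_t)|^2
\]
for almost every $t$. Consequently $\ell(t)\le e^{\lambda t/2}d(x,y)$, and for each finite $t_0$,
\[
\int_0^{t_0}e^{-\lambda t}\frac{\ell(t)}{\sinh\ell(t)}\,|T(x_t)-T(y_t)|^2\,dt\le d(x,y)^2.
\]
As $y\to x$, the factor $\ell/\sinh\ell$ tends to $1$ uniformly on $[0,t_0]$. So the map $x\mapsto(e^{-\lambda t/2}T(x_t))_{t\le t_0}$, with values in an $L^2$ space, has $\lip\le1$ everywhere. It is therefore $1$-Lipschitz. Letting $t_0\to\infty$, we obtain for all $x,y$
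\begin{equation}\label{eq:int}
\int_0^\infty\lambda e^{-\lambda t}\,|T(x_t)-T(y_t)|^2\,dt\le\lambda\,d(x,y)^2.
\end{equation}

Define $\widehat F=(F',\Psi)\colon X\to H\oplus L^2((0,\infty)\times X)$ by
\[
F'(x)=\int_0^\infty\lambda e^{-\lambda t}G(x_t)\,dt,\qquad
\Psi(x)(t,z)=\sqrt{\lambda e^{-\lambda t}\,s\,q_{x_t}(z)}.
\]
By \eqref{eq:int} and Jensen's inequality, $\widehat F$ is Lipschitz with constant $\sqrt\lambda\le1+\rho$. Lemma \ref{lem:moment} gives
\begin{equation}\label{eq:move}
|G(x_t)-F(x)|\le2\rho+\rho t.
\end{equation}
Hence $|F'-F|\le3\rho$. Also $|\Psi|=\sqrt s\le\rho$, so $|\widehat F-F|\le4\rho$.

Finally, let $d(x,y)\ge40\rho$. If $|F(x)-F(y)|\ge20\rho$, then $|F'(x)-F'(y)|\ge14\rho$ and we are done. Otherwise, \eqref{eq:move} shows that for $t\le1$
\[
d(x_t,y_t)-|G(x_t)-G(y_t)|\ge38\rho-26\rho=12\rho.
\]
By Lemma \ref{lem:sep}, $|\Psi(x)-\Psi(y)|^2\ge s(1-e^{-\lambda})\ge s/4=\rho^2/(4n)$.
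\end{proof}

\subsection{Embedding into Hilbert space}\label{sec:all}

Let $b$ be the least integer with $2^b\ge128\sqrt n$, and put
\[
L=640\sqrt{nb}\le C\sqrt{n\log n}.
\]

\begin{theorem}\label{thm:hilbert}
There is a $1$-Lipschitz map $F$ from $X$ to Hilbert space such that
\[
|F(x)-F(y)|\ge\frac{\min(d(x,y),1)}{L}\qquad\text{for all }x,y\in X.
\]
\end{theorem}

\begin{proof}
Fix $j\in\{1,\dots,b\}$. For $i\ge0$ let $\rho_i=2^{-j-bi}$ and $\kappa_i=\prod_{i'<i}(1+\rho_{i'})$, so that $1\le\kappa_i\le2$. We construct $\kappa_i$-Lipschitz maps $F_i$ into an increasing sequence of Hilbert spaces. Start with $F_0=0$. To get $F_{i+1}$, apply Theorem \ref{thm:refine} to $F_i/\kappa_i$ at the scale $\rho_i$, and multiply the result by $\kappa_i$.

Then $|F_{i+1}-F_i|\le8\rho_i$. So the maps converge uniformly, in the completion of the union of the targets, to a $2$-Lipschitz map $F^{j}$. If $d(x,y)\ge40\rho_i$, then
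\[
|F^j(x)-F^j(y)|\ge\frac{\rho_i}{2\sqrt n}-16\sum_{i'>i}\rho_{i'}\ge\frac{\rho_i}{2\sqrt n}-\frac{32\rho_i}{2^b}\ge\frac{\rho_i}{4\sqrt n}.
\]
Let $F=(F^1,\dots,F^b)/(2\sqrt b)$, which is $1$-Lipschitz. Given $x\ne y$, take the largest $\rho\in\{1/2,1/4,\dots\}$ with $40\rho\le d(x,y)$. It occurs in one of the $b$ sequences, and $\rho\ge\min(d(x,y),1)/80$. The lower bound follows.
\end{proof}

\subsection{Active scales}\label{sec:active}

We now show that most pairs of points are separated by strainer maps, and that the remaining pairs occupy few scales near each point. Write $r_l=2^{-l}$ for $l\ge0$. When a pair $x,y$ is fixed, we write $\Delta f=f(x)-f(y)$.

We choose constants, depending only on $n$, by downward induction on $k=n,\dots,0$. Start with $\delta_{n+1}=\delta(n)$. Given $\delta_{k+1}$, let $\theta_k$ be given by Lemma \ref{lem:dich} for $\delta'=\delta_{k+1}$. Spaces of directions have curvature $\ge1$ and dimension $n-1$. So there is a bound $P_k$ for the number of directions at a point with pairwise angles greater than $\theta_k$. Choose $\Lambda_k\ge100$ such that
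\[
P_k\lceil\log_2(30\Lambda_k)\rceil\le\Lambda_k^2.
\]
Then choose $\delta_k\le\delta(n)$ so small that Lemma \ref{lem:dich} holds with $\Lambda=\Lambda_k$ and $\delta=2\delta_k$.

Call $l$ \emph{$k$-bad at $p$} if some geodesic from $p$ of length at least $r_l/10$ makes an angle greater than $\theta_k$ with every geodesic from $p$ of length at least $3\Lambda_kr_l$. If $l$ and $l'$ are both $k$-bad at $p$ and $r_l\ge30\Lambda_kr_{l'}$, then the two geodesics that witness this make an angle greater than $\theta_k$. Hence
\begin{equation}\label{eq:bad}
\text{at most $\Lambda_k^2$ indices $l$ are $k$-bad at any given point.}
\end{equation}

For $0\le k\le n+1$, let $R_k(x)$ be the supremum of those $r\in[0,1]$ for which every point of $B(x,r)$ has a $(k,\delta_k)$-strainer of size at least $r$. These functions are $1$-Lipschitz. We have $R_0\equiv1$ and $R_{n+1}\equiv0$.

\begin{lemma}\label{lem:charts}
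There are $\beta=\beta(n)>0$ and $3$-Lipschitz maps $g_1,\dots,g_n\colon X\to\R^{N(n)}$ with the following property. Suppose that $d(x,y)<\beta R_k(x)$ and $|\Delta g_k|<d(x,y)/5$. Then some collection of $k$ pairs is a $(k,2\delta_k)$-strainer of size at least $R_k(x)/8$ at every point of $B(x,\beta R_k(x))$. Its strainer map $\varphi$ is $2$-Lipschitz on this ball and satisfies $|\Delta\varphi|\le d(x,y)/2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:part} with $R=R_k$ and $\tau=\sigma(\delta_k)/10$. Apply Lemma \ref{lem:stable} at $p_\alpha$ with $r=R(p_\alpha)/2$. This gives a $(k,2\delta_k)$-strainer of size at least $R(p_\alpha)/4$ at all points of $B(p_\alpha,4t_\alpha)$, whose strainer map $\varphi_\alpha$ is $2$-Lipschitz there. Put $a_\alpha=t_\alpha/(2K\sqrt n)$ and
\[
w_\alpha=a_\alpha\big(\cos(\varphi_\alpha^i/a_\alpha),\,\sin(\varphi_\alpha^i/a_\alpha)\big)_{i\le k}\in\R^{2k}.
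\]
The map $g=(\psi_\alpha w_\alpha)_\alpha$ satisfies $|g|\le R$. At a point of $\Omega$ we have
\[
\lip g\le2+\lip\psi\cdot\max_\alpha|w_\alpha|\le3,
\]
where the maximum is over those $\alpha$ whose ball $B(p_\alpha,4t_\alpha)$ contains the point.

Colour the indices with $K+1$ colours, so that balls $B(p_\alpha,4t_\alpha)$ of the same colour are disjoint. Define $g_k$ by adding up the components of $g$ within each colour, and set $g_k=0$ outside $\Omega$. Then $\lip g_k\le3$ on $\Omega$. Outside $\Omega$ we have $\lip g_k\le1$, because $|g_k|\le R$. So $g_k$ is $3$-Lipschitz.

If $\beta$ is small and $d(x,y)<\beta R(x)$, then $|\Delta\psi|\le1$. Moreover, each $\alpha$ with $\psi_\alpha(x)+\psi_\alpha(y)>0$ satisfies $B(x,\beta R(x))\subset B(p_\alpha,4t_\alpha)$ and $d(x,y)\le a_\alpha$. These indices have distinct colours. Since $|w_\alpha|$ is constant,
\[
|\Delta g_k|^2=|\Delta g|^2\ge\sum_\alpha\psi_\alpha(x)\psi_\alpha(y)|\Delta w_\alpha|^2\ge\frac4{\pi^2}\sum_\alpha\psi_\alpha(x)\psi_\alpha(y)|\Delta\varphi_\alpha|^2.
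\]
Here $\sum\psi_\alpha(x)\psi_\alpha(y)\ge1/2$. If each of these indices had $|\Delta\varphi_\alpha|>d(x,y)/2$, we would get $|\Delta g_k|\ge d(x,y)/(\pi\sqrt2)\ge d(x,y)/5$. So one of the $\varphi_\alpha$ is as required.
\end{proof}

Fix $\Gamma=\Gamma(n)$ larger than all the numbers $\Lambda_k/\beta$ and $4/\delta_k$. Let $Z_{k,l}$ be the set of points $x$ such that $l$ is $k$-bad at every point of $B(x,\Lambda_kr_l/2)$. The \emph{active set} at the scale $r_l$ is
\[
A_l=\bigcup_{k=0}^n\Big(\{r_l/100\le R_k\le\Gamma r_l\}\cup Z_{k,l}\Big).
\]

\begin{lemma}\label{lem:cover}
Let $r_l\le d(x,y)<2r_l$. Then one of $x,y$ lies in $A_l$, or $|\Delta g_k|\ge d(x,y)/5$ for some $k$.
\end{lemma}

\begin{proof}
Write $r=r_l$. Let $k\le n$ be the largest index with $\max(R_k(x),R_k(y))\ge r/100$, and say $R_k(x)\ge r/100$. If $R_k(x)\le\Gamma r$, then $x\in A_l$. So suppose that $R_k(x)>\Gamma r$, and that the second alternative of the lemma fails.

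Lemma \ref{lem:charts} gives a $(k,2\delta_k)$-strainer of size at least $r/(2\delta_k)$ at all points of $B(x,\Lambda_kr)$. Its strainer map is $2$-Lipschitz there, and $|\Delta\varphi|\le d(x,y)/2$. For $k=0$ we use the empty strainer. Note also that $r<1/\Gamma\le2\delta_k$.

Both $R_{k+1}(x)$ and $R_{k+1}(y)$ are less than $r/100$. So there are points $x'\in B(x,r/100)$ and $y'\in B(y,r/100)$ which have no $(k+1,\delta_{k+1})$-strainer of size at least $r/100$. They satisfy
\[
d(x',y')-|\varphi(x')-\varphi(y')|\ge d(x,y)/2-6r/100\ge r/4.
\]
Lemma \ref{lem:dich} now applies at every $p\in B(x,\Lambda_kr/2)$, and shows that $l$ is $k$-bad at $p$. Thus $x\in Z_{k,l}$.
\end{proof}

\begin{lemma}\label{lem:cutoff}
There are Lipschitz functions $\chi_l\colon X\to[0,1]$, equal to $1$ on $A_l$, and a number $M=M(n)$ such that for every $x$:
\begin{itemize}
\item $\sum_lr_l^2\,(\lip\chi_l(x))^2\le Cn$;
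\item $d(x,\supp\chi_l)\le r_l/400$ for at most $M$ indices $l$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\omega$ be equal to $1$ on $[1/100,\Gamma]$, equal to $0$ outside $(1/200,2\Gamma)$, and affine on the two remaining intervals. Let $\chi_l$ be the maximum, over $0\le k\le n$, of the functions
\[
\omega(R_k/r_l)\qquad\text{and}\qquad\Big(1-\frac{4\,d(\cdot,Z_{k,l})}{\Lambda_kr_l}\Big)_+ .
\]
Fix $x$ and $k$. The first function has $\lip\le200/r_l$ at $x$, and this is zero for all but four values of $l$. The second has $\lip\le4/(\Lambda_kr_l)$ at $x$, and this is zero unless $l$ is $k$-bad at $x$. By \eqref{eq:bad}, the sum is at most $(n+1)(4\cdot200^2+16)$.

If $d(x,\supp\chi_l)\le r_l/400$, then for some $k$ either $R_k(x)/r_l\in[1/400,3\Gamma]$, or $l$ is $k$-bad at $x$. This gives the second claim.
\end{proof}

\subsection{Reducing the dimension}

\begin{proposition}\label{prop:finite}
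There are $\varepsilon=\varepsilon(n)\in(0,1]$ and a $C$-Lipschitz map $\Phi\colon X\to\R^{N(n)}$ such that
\[
|\Phi(x)-\Phi(y)|\ge\frac{d(x,y)}{50L}\qquad\text{whenever }d(x,y)\le\varepsilon.
\]
\end{proposition}

\begin{proof}
We start from the map $F$ of Theorem \ref{thm:hilbert} and go through the scales from coarse to fine. At each scale we split off a locally finite dimensional part near the active set, and pass the remainder to the next scale.

\medskip\noindent\textbf{Partitions.}
Let $\eta=1/(K\sqrt M)$. Choose $l_0$ with $100r_{l_0}\le\eta$, and let $\varepsilon=r_{l_0}$. For $l\ge l_0$, apply Lemma \ref{lem:part} with $R\equiv100r_l/\eta$ and $\tau=1/100$. We get $(r_l/\eta)$-separated points $p_{l,\alpha}$, and a map $\psi^l$ with $\lip\psi^l\le1/(r_l\sqrt M)$. Define unit vectors
\[
\zeta^l=\big(\cos(\pi\chi_l/2),\ \sin(\pi\chi_l/2)\,\psi^l\big)\in\R\oplus\ell_2,
\]
and put $a_l=r_l/L$. By Lemma \ref{lem:cutoff}, $\sum_la_l^2(\lip\zeta^l)^2\le Cn/L^2\le C$ everywhere. Applying this to finite partial sums, we find that for all pairs of points
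\begin{equation}\label{eq:zeta}
\sum_{l\ge l_0}a_l^2\,|\Delta\zeta^l|^2\le C\,d(x,y)^2.
\end{equation}

\medskip\noindent\textbf{The recursion.}
Set $E_{l_0}=F$. Given a Hilbert space valued map $E_l$, let
\[
V_l=W_{a_l}\circ E_l,\qquad Y_l=\zeta^l\otimes V_l.
\]
Thus $Y_l$ has a first component $\cos(\pi\chi_l/2)V_l$, and one further component for each $\alpha$. We will choose finite dimensional subspaces $H_{l,\alpha}$ of the target of $V_l$. Let $\Pi_l$ be the orthogonal projection which kills the first component, and projects the $\alpha$ component to $H_{l,\alpha}$. Put
\[
f_l=\Pi_lY_l,\qquad E_{l+1}=Y_l-f_l.
\]
Then $|f_l|^2+|E_{l+1}|^2=a_l^2$. Since $|V_l|=a_l$ and $|\zeta^l|=1$,
\[
|\Delta f_l|^2+|\Delta E_{l+1}|^2=|\Delta Y_l|^2=|\Delta V_l|^2+\langle V_l(x),V_l(y)\rangle\,|\Delta\zeta^l|^2,
\]
and the inner product lies in $[0,a_l^2]$. Let
\[
S_l=\sum_{l_0\le j<l}|\Delta f_j|^2+|\Delta E_l|^2.
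\]
Both inequalities in \eqref{eq:wrap} now apply, and give
\begin{equation}\label{eq:S}
\frac{S_l}{1+S_l/2a_l^2}\le S_{l+1}\le S_l+a_l^2|\Delta\zeta^l|^2.
\end{equation}
By \eqref{eq:zeta}, $S_l\le C\,d(x,y)^2$ for all $l$, whatever the subspaces are.

In particular $V_l$ is $C$-Lipschitz. Let $H_{l,\alpha}$ be spanned by the values of $V_l$ on a fine net in $B(p_{l,\alpha},2r_l/\eta)$. We choose the net so that $V_l$ stays within $a_l/100$ of $H_{l,\alpha}$ on that ball. By Bishop--Gromov we can arrange that $\dim H_{l,\alpha}\le N_1(n)$. On $A_l$ the first component of $Y_l$ vanishes, so
\begin{equation}\label{eq:rem}
|E_{l+1}|\le a_l/100\quad\text{on }A_l.
\end{equation}

\medskip\noindent\textbf{Active pairs are separated.}
Suppose that $l\ge l_0$, that $r_l\le d(x,y)<2r_l$, and that $x\in A_l$. We claim that
\begin{equation}\label{eq:low}
\sum_{l_0\le j\le l}|\Delta f_j|^2\ge(a_l/20)^2.
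\end{equation}
Theorem \ref{thm:hilbert} gives $S_{l_0}\ge a_l^2$. By \eqref{eq:S}, $1/S_{j+1}\le1/S_j+1/(2a_j^2)$. Summing over $l_0\le j\le l$ gives $S_{l+1}\ge a_l^2/2$.

We may assume that $|\Delta f_l|\le a_l/20$. By \eqref{eq:rem}, $|f_l(x)|\ge0.99a_l$. So $|f_l(y)|\ge0.94a_l$, and hence $|E_{l+1}(y)|\le0.35a_l$. Therefore $|\Delta E_{l+1}|^2\le a_l^2/4$. The sum in \eqref{eq:low} is then at least $a_l^2/4$, which proves the claim.

\medskip\noindent\textbf{Colouring.}
Call the nonzero components $f_{l,\alpha}$ of $f_l$ the \emph{pieces of level $l$}, and view each as a map into $\R^{N_1}$. The support of $f_{l,\alpha}$ lies in $\supp\chi_l$ and in the closure of $B(p_{l,\alpha},2r_l/\eta)$. Say that two distinct pieces, of levels $j\le l$, \emph{conflict} if the distance between their supports is at most $2^{12}r_l$.

A piece of level $l$ conflicts with at most $N_2(n)$ pieces of levels $j\le l$. Indeed, let $x$ be a point of its support. The supports of all these pieces come within $Qr_l$ of $x$, where $Q=2^{12}+4/\eta$. By Lemma \ref{lem:cutoff}, at most $M$ levels with $r_j\ge400Qr_l$ can occur. There are at most $1+\log_2(400Q)$ other levels $j\le l$. On each level, Bishop--Gromov bounds the number of pieces in terms of $n$.

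Proceeding level by level, we can therefore colour all pieces with $N_2+1$ colours so that conflicting pieces have different colours. Define $f\colon X\to\R^{N_1(N_2+1)}$ by adding up the pieces within each colour. Pieces of the same colour have disjoint supports. So at most two of them contribute to $\Delta f$, and
\[
|\Delta f|^2\le2\sum_l|\Delta f_l|^2\le C\,d(x,y)^2.
\]

Let $x,y,l$ be as in \eqref{eq:low}. The pieces of level at most $l+10$ whose supports meet $\{x,y\}$ conflict with each other, so their colours are distinct. Their contribution to $\Delta f$ therefore has norm at least $a_l/20$. At any point, the contribution of all the higher levels to $f$ has norm at most $(\sum_{j>l+10}a_j^2)^{1/2}\le2^{-10}a_l$. Hence
\[
|\Delta f|\ge a_l/20-2^{-9}a_l\ge a_l/25\ge d(x,y)/(50L).
\]

Finally let $\Phi=(f,\,g_1/\sqrt n,\dots,g_n/\sqrt n)$. This map is $C$-Lipschitz. If $0<d(x,y)\le\varepsilon$, then by Lemma \ref{lem:cover} either the last estimate applies, or $|\Delta\Phi|\ge d(x,y)/(5\sqrt n)$. Since $L\ge\sqrt n$, the proof is complete.
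\end{proof}

\subsection{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each integer $i\ge1$, the space $(X,d/i)$ has curvature $\ge-1$. Apply Proposition \ref{prop:finite} to it and scale back. We get $C$-Lipschitz maps $\Phi_i\colon X\to\R^{N(n)}$ with $|\Delta\Phi_i|\ge d(x,y)/(50L)$ whenever $d(x,y)\le i\varepsilon$. Translate them so that they vanish at a fixed point. By Arzel\`a--Ascoli, a subsequence converges to a map with distortion at most $CL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $A$ be the subset, and take $F$ from Theorem \ref{thm:hilbert}. Choose an $\varepsilon/(4L)$-net in $A$, of cardinality bounded in terms of $n$ and $D$. Let $\Pi$ be the orthogonal projection to the span of the values of $F$ on this net. If $x,y\in A$ and $d(x,y)\ge\varepsilon$, then
\[
|\Pi F(x)-\Pi F(y)|\ge\frac{\min(d(x,y),1)}{L}-\frac{\varepsilon}{2L}\ge\frac{d(x,y)}{2L(1+D)}.
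\]
Closer pairs are separated by the map $\Phi$ of Proposition \ref{prop:finite}. So $(\Phi,\Pi F)$ is the required embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orb}]
These are Alexandrov spaces with curvature $\ge0$ and dimension at most $n$ \cite{BGP}. Multiply by a Euclidean factor if necessary, and apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nash}]
Let $(X,g)$ be the manifold. Theorem \ref{thm:main} gives a $1$-Lipschitz map $f$ with $|\Delta f|\ge d(x,y)/L'$, where $1\le L'\le C\sqrt{n\log n}$. By Nash's theorem \cite{Nash}, there is a smooth isometric embedding $\iota$ of $X$ into a Euclidean space whose dimension depends only on $n$. By compactness, there is $r>0$ such that $|\Delta\iota|\ge d(x,y)/2$ whenever $d(x,y)\le r$.

Using a partition of unity and mollification, choose a smooth $2$-Lipschitz map $\tilde f$ with $|\tilde f-f|\le r/(4L')$. The map $(\tilde f/4,\iota/2)$ satisfies the lower bound $d(x,y)/(8L')$ for all pairs. It pulls the Euclidean metric back to a tensor $g'\le g/2$. Let $\iota'$ be a Nash embedding of the Riemannian metric $g-g'$. Then $(\tilde f/4,\iota/2,\iota')$ is a smooth isometric embedding with distortion at most $8L'$.
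\end{proof}

\section{Appendix: two lemmas on strainers}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Slide the points of the strainer along geodesics towards $p$, until they are at distance exactly $r$. This does not decrease the comparison angles. Comparison angles depend continuously on the ratios of the side lengths to $r$, uniformly for $r\le1$. So for small $\sigma$ the new points form a $(k,2\delta)$-strainer of size at least $r/2$ at every point of $B(p,4\sigma r)$.

Consider a point of this ball with tangent cone $\R^n$. The angle between directions to $a_i$ and $a_j$, $i\ne j$, is at least $\pi/2-2\delta$. The three angles between directions to $a_i,b_i,a_j$ add up to at most $2\pi$, so this angle is also at most $\pi/2+4\delta$. Since $\delta\le1/(100n)$, it follows that $|\nabla\langle e,\varphi\rangle|\le2$ almost everywhere in the ball, for each unit vector $e\in\R^k$. Geodesics between points of $B(p,\sigma r)$ stay in $B(p,4\sigma r)$. Now apply Lemma \ref{lem:calc}(a).
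\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dich}]
Choose $\theta\le1/10$ with the following property. If a Euclidean triangle has two sides in $[1-2\theta,1+\theta]$ and third side at least $2(1-\theta)$, then its angle opposite the third side exceeds $\pi-\delta'/2$.

Suppose that the lemma fails for some $\Lambda$ and $k$, along a sequence of examples with $\delta\to0$. Rescale each example so that $r=1$. The lower curvature bounds tend to $0$. After passing to a subsequence, the spaces, pointed at $p$, converge to an Alexandrov space of nonnegative curvature. The geodesics from $p$ to the points of the strainer converge to $k$ pairwise orthogonal lines. By the splitting theorem the limit is $\R^k\times Y$, with base point $(0,o)$. The functions $d(a_i,p)-d(a_i,\cdot)$ converge to $1$-Lipschitz functions with slope $1$ along these lines, hence to the coordinates of $\R^k$.

Let $x$ and $y$ converge to $(\xi,w)$ and $(\xi',w')$. Their distance is at least $|\xi-\xi'|+1/4$, so $d(w,w')\ge1/4$. By symmetry we may assume that $t=d(o,w)\in[1/8,\Lambda]$.

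In the approximating spaces, take geodesics from $p$ to points converging to $(0,w)$. They are eventually longer than $1/10$. Since the conclusion of the lemma fails, each of them makes an angle at most $\theta$ with a geodesic from $p$ of length $3\Lambda$. Passing to the limit and using \eqref{eq:hinge}, we get a geodesic $\gamma$ from $(0,o)$ of length $3\Lambda$ with $d(\gamma(t),(0,w))\le\theta t$.

The projection $\gamma_Y$ of $\gamma$ to $Y$ is minimizing, and its constant speed lies in $[1-\theta,1]$. Put $w^+=\gamma_Y(2t)$. Then
\[
d(o,w)=t,\qquad(1-2\theta)t\le d(w,w^+)\le(1+\theta)t,\qquad d(o,w^+)\ge2(1-\theta)t.
\]
So the Euclidean comparison angle at $w$ between $o$ and $w^+$ exceeds $\pi-\delta'/2$. Let $e_1,\dots,e_k$ be the standard basis of $\R^k$. The pair $(\xi,o),(\xi,w^+)$ and the $k$ pairs $(\xi\pm e_i,w)$ form a $(k+1,\delta'/2)$-strainer at $(\xi,w)$, with respect to Euclidean comparison angles. Its size is at least $1/10$. Far enough along the sequence, nearby points form a $(k+1,\delta')$-strainer at $x$ of size at least $1/100$. This contradicts the assumption on $x$.
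\end{proof}

\end{document}
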